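\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}

\title{On series of dilates and translates of positive functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all convergence sets of the series $\sum f(nx)$ with $f\ge0$
measurable: they are exactly the measurable sets closed under multiplication by
positive integers. We also solve this problem when $n$ runs through the
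semigroup generated by an arbitrary infinite set $P$ of primes. There the
zero-one law holds if and only if $P$ has boundedly many elements in the
intervals $[x,2x]$.

For periodic integrable $f$ we prove that $\sum_{n\le N}f(nx)=o(N\log N)$
almost everywhere. This is best possible, and it answers a question of Quas and
Wierdl on Khinchin's conjecture.

Finally, we prove the converse of Jessen's theorem. The Riemann sums of every
integrable function converge almost everywhere along a set of integers if and
only if this set is a finite union of divisibility chains.
\end{abstract}

\section{Introduction}

Around 1970 J.~A.~Haight \cite{H} and H.~von Weizs\"acker \cite{W} raised the
following question.

{\it If $f\ge 0$ is measurable on $(0,\infty)$, must $\sum_{n=1}^\infty f(nx)$
be either finite almost everywhere or infinite almost everywhere?}

Buczolich and Mauldin \cite{BM} found a characteristic function for which the
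series diverges on one interval and converges almost everywhere on another.
Together with Kahane \cite{BKM} they then studied an additive version. For a
set $\Lambda\subset[0,\infty)$ whose only accumulation point is $+\infty$ and a
Lebesgue measurable $f:\R\to[0,\infty)$ put
\[
s(x)=\sum_{\lambda\in\Lambda}f(x+\lambda),\qquad
C(f,\Lambda)=\{x:s(x)<\infty\},\qquad D(f,\Lambda)=\R\setminus C(f,\Lambda).
\]
The original series corresponds to $\Lambda=\{\log n:n\in\N\}$.

\begin{definition}
We call $\Lambda$ of type 1 if for each $f$ one of the sets $C(f,\Lambda)$,
$D(f,\Lambda)$ is null, and of type 2 otherwise.
\end{definition}

Once the zero-one law fails, one wants to know what the convergence set can be.
Question 2 of \cite{BKM} is of this kind.

\begin{question}\label{q1}
For which open sets $G_1,G_2$ can one arrange that $G_1\subset C(f,\Lambda)$
and $G_2\subset D(f,\Lambda)$?
\end{question}

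Buczolich, Maga and V\'ertesy \cite{BMV} constructed a special $\Lambda$, with
decreasing gaps, for which every open set is a divergence set up to a null set.
For the Haight--Weizs\"acker series itself only particular configurations were
known, such as the two intervals of \cite{BM} and the two half-lines of
\cite{BKM}. The subject is surveyed in \cite{B}.

The periodic case is older. Khinchin \cite{Kh} conjectured that
$\frac1N\sum_{n\le N}f(nx)$ tends to $\int_0^1f$ almost everywhere if $f$ is a
$1$-periodic characteristic function. Marstrand \cite{M} disproved this, and
other counterexamples are due to Bourgain \cite{Bo} and to Quas and Wierdl
\cite{QW}, who studied how fast the averages can grow. For $f\in L^1$ the
Borel--Cantelli lemma bounds the averages by
$\log N(\log\log N)^{1+\varepsilon}$. The critical rate was left open in
\cite[Question 7.4]{QW}, and it is the first open problem listed in \cite{B}.

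\begin{question}\label{q2}
Is there a $1$-periodic $f\in L^1[0,1]$ for which
$\frac1{N\log N}\sum_{n\le N}f(nx)$ diverges almost everywhere?
\end{question}

The other basic examples of the theory are the sets
$\bigcup_k\big(n_k^{-1}\Z\cap[k,k+1)\big)$, see \cite{BKM,BHMV2}. For these
sets and $1$-periodic $f$, the $k$th block of $s(x)$ equals $n_kR_{n_k}f(x)$,
where
\[
R_nf(x)=\frac1n\sum_{j=0}^{n-1}f\Big(x+\frac jn\Big)
\]
is the Riemann sum. A set of positive integers is a \emph{chain} if of any two
of its elements one divides the other. The following theorem, whose dyadic case
is used in \cite{BHMV1} to produce type 1 sets, dates from 1934.

\begin{theorem}[Jessen \cite{J}]\label{jessen}
If $f\in L^1(\T)$, then $R_nf\to\int f$ almost everywhere as $n\to\infty$ along
any infinite chain.
\end{theorem}

Rudin \cite{R} showed that along the primes, for instance, convergence fails
even for bounded $f$. Further positive and negative results for particular
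classes of sequences are in \cite{DP,BW,K}. Ruch and Weber \cite{RW} record the
arithmetical characterization of the good sequences as an open problem.

In Section \ref{sec2} we describe all convergence sets of the
Haight--Weizs\"acker series, with no exceptional null set. This is a case of
Theorem \ref{main}, which treats every free semigroup with infinitely many
generators and finds the exact threshold for the zero-one law in that class. In
Section \ref{sec3} we answer Question \ref{q2} in the negative by proving a
weak type inequality at the critical rate (Theorem \ref{khin}). In Section
\ref{sec4} we characterize the sequences along which the Riemann sums of all
integrable functions converge (Theorem \ref{conv}). We do not settle the
corresponding problem for Riemann sums in $L^p$, $p>1$.

\section{The convergence sets of $\sum f(nx)$}\label{sec2}

We write $\mu$ for Lebesgue measure, $\N_0=\N\cup\{0\}$, and $\|x\|$ for the
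distance from $x$ to $\Z$. A set is conull if its complement is null.

In this section $\Gamma=\{\gamma_1<\gamma_2<\dots\}$ is an unbounded set of
positive numbers, linearly independent over the rationals. Let $\Lambda$ be the
set of finite sums $\sum a_j\gamma_j$ with $a_j\in\N_0$, and let $G$ be the
group generated by $\Gamma$. Every $g\in G$ has a unique expansion in the
$\gamma_j$. We say that $\gamma_j$ \emph{occurs} in $g$ if its coefficient is
not zero. We call $\Gamma$ \emph{thin} if
\[
\sup_t\#(\Gamma\cap[t,t+1])<\infty ,
\]
and \emph{thick} otherwise.

\begin{theorem}\label{main}
A set $C\subset\R$ equals $C(f,\Lambda)$ for some measurable
$f:\R\to[0,\infty)$ if and only if the following two conditions hold.
\begin{itemize}
\item[(i)] $C$ is measurable and $C+\Lambda\subset C$.
\item[(ii)] If $\Gamma$ is thin, then $C$ is null or conull.
\end{itemize}
One can always take $f$ to be a characteristic function. In particular,
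$\Lambda$ is of type 1 if and only if $\Gamma$ is thin.
\end{theorem}

If $P$ is an infinite set of primes, the theorem applies to $\Gamma=\log P$,
which is thin exactly when $\sup_x\#(P\cap[x,2x])<\infty$. The set of all
primes gives a thick $\Gamma$, and we obtain the following.

\begin{corollary}
A set $C\subset(0,\infty)$ is the set of convergence of
$\sum_{n=1}^\infty f(nx)$ for some measurable $f\ge0$ if and only if $C$ is
measurable and $nC\subset C$ for every $n\in\N$.
\end{corollary}

\begin{remark}
Thus for $\Lambda=\{\log n\}$ the pair $G_1,G_2$ of Question \ref{q1} can be
realized if and only if $(G_1+\Lambda)\cap G_2=\emptyset$. For continuous $f$
Baire's theorem gives further restrictions, see \cite{BKM,BMV}.

The threshold in Theorem \ref{main} differs from the one in Khinchin's problem.
By \cite{QW}, the averages of $f(nx)$ along the semigroup generated by $P$ fail
to converge for some $f\in L^1(\T)$ as soon as $P$ is infinite.
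\end{remark}

The first lemma refines the use of Kronecker's theorem in \cite{BM} and in
\cite[Theorem 5]{BKM}. We need that theorem in the following form: if
$\theta_1,\dots,\theta_m$ are independent over the rationals, then
$\{(t\theta_1,\dots,t\theta_m):t\ge1\}$ is dense modulo $\Z^m$.

\begin{lemma}\label{thick}
Let $\Gamma$ be thick, and let $A,B$ be compact sets with
$(B+\Lambda)\cap A=\emptyset$. For all $\varepsilon>0$ and $L\in\R$ there is a
compact set $E\subset(L,\infty)$ such that
\[
A\subset E-\Lambda\qquad\text{and}\qquad
\mu\big(B\cap(E-\Lambda)\big)<\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose $r$ with $A\cup B\subset[-r,r]$, and an integer $K\ge6$ with
$6(2r+2)/K<\varepsilon$. The set $A-\Lambda$ is closed and disjoint from $B$,
so the two sets are at distance at least some $\delta>0$. As $\Gamma$ is thick,
it contains distinct elements $\beta_1,\dots,\beta_K>L+r$ with
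$|\beta_i-\beta_l|<\delta$ for all $i,l$.

Let $\Lambda'$ be the finite set of those $\lambda\in\Lambda$ with
$\lambda\le2r+\max_i\beta_i$ in which no $\beta_i$ occurs. By Kronecker's
theorem there is $t\ge1$ such that
\[
\Big\|t\beta_i+\frac iK\Big\|<\frac1K\quad(1\le i\le K),\qquad
\|t\lambda\|<\frac1K\quad(\lambda\in\Lambda').
\]
Put
\[
E=\Big\{y\in\bigcup_{i=1}^K(A+\beta_i):\ \|ty\|\le\frac2K\Big\}.
\]
If $a\in A$, choose $i$ with $\|ta-i/K\|\le1/K$. Then $a+\beta_i\in E$, which
proves that $A\subset E-\Lambda$.

Now suppose that $b\in B$, $\lambda\in\Lambda$ and $b+\lambda\in E$, say
$b+\lambda=a+\beta_i$ with $a\in A$. If some $\beta_l$ occurred in $\lambda$,
then the point $a-(\lambda-\beta_l)$ of $A-\Lambda$ would be at distance
$|\beta_i-\beta_l|<\delta$ from $b$, which is impossible. Hence
$\lambda\in\Lambda'$, and so $\|tb\|\le3/K$. The points of $[-r,r]$ with this
property lie in at most $2rt+2$ intervals of length $6/(Kt)$. The total length
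of these intervals is less than $\varepsilon$.
\end{proof}

\begin{lemma}\label{thin}
If $\Gamma$ is thin, then $\Lambda$ is of type 1.
\end{lemma}

\begin{proof}
Suppose that $C=C(f,\Lambda)$ has positive measure. We have
$s(x+\lambda)\le s(x)$ for $\lambda\in\Lambda$, so $C+\Lambda\subset C$. Fix a
compact set $B\subset C$ of positive measure on which $s$ is bounded. Irrational
rotations are ergodic, and therefore
\begin{equation}\label{erg}
B+\N_0\gamma_i+\Z\gamma_j\ \text{ is conull whenever }i\ne j.
\end{equation}

Let $\Lambda_j$ consist of those elements of $\Lambda$ in which none of
$\gamma_1,\dots,\gamma_{j-1}$ occurs, and put
$F_j(x)=\sum_{\lambda\in\Lambda_j}f(x+\lambda)$. Sorting the terms by the
smallest generator that occurs, we get
\begin{equation}\label{sort}
F_J(x)=f(x)+\sum_{j\ge J}F_j(x+\gamma_j).
\end{equation}
The plan is to exchange a large generator $\gamma_j$ for a sum of smaller ones,
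in such a way that the starting point moves into $B$. For $j\ge3$ put
\[
U_j=\N_0\gamma_1+\N_0\gamma_2+\big(\{0\}\cup\{\gamma_i:3\le i<j\}\big),\qquad
X_j=\{x:\ x+\gamma_j\notin B+U_j\}.
\]

\medskip
\textbf{Step 1.} {\it Almost every $x$ belongs to only finitely many $X_j$.}

Let $W=B+\N_0\gamma_1+\N_0\gamma_2$ and $\omega=\gamma_1+\gamma_2$, so that
$W+\omega\subset W$. By \eqref{erg} the sets
\[
Y_r=\{x\in[-r,r]:\ x+r\omega\in W\},\qquad r\in\N,
\]
increase to a conull set. Fix $r$. Write $\gamma_j=n_j\omega+\rho_j$ with
$n_j\in\N_0$ and $0\le\rho_j<\omega$, and put
\[
Z_j=(X_j\cap Y_r)+\rho_j\subset[-r,r+\omega].
\]
We claim that $Z_j\cap Z_l=\emptyset$ if $3\le j<l$ and $n_l-n_j\ge r$.
Otherwise $x+\rho_j=x'+\rho_l$ for some $x\in Y_r$ and $x'\in X_l$. Then
\[
x'+\gamma_l=x+(n_l-n_j)\omega+\gamma_j\in W+\gamma_j\subset B+U_l,
\]
which contradicts $x'\in X_l$.

Since $\Gamma$ is thin, the claim shows that the sets $Z_j$ have bounded
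overlap. Hence $\sum_j\mu(X_j\cap Y_r)=\sum_j\mu(Z_j)<\infty$, and the
Borel--Cantelli lemma applies.

\medskip
\textbf{Step 2.} {\it For almost every $x$ the sum of $F_j(x+\gamma_j)$ over
those $j\ge3$ for which $x\notin X_j$ is finite.}

Take any $r$ with $B\subset[-r,r]$. If $x\in[-r,r]\setminus X_j$, then
$x+\gamma_j=b+u$ with $b\in B$, $u\in U_j$ and $|u-\gamma_j|\le2r$. Therefore
\[
\sum_{j\ge3}\int_{[-r,r]\setminus X_j}F_j(x+\gamma_j)\,dx
\le\sum_{j\ge3}\ \sum_{\substack{u\in U_j\\|u-\gamma_j|\le2r}}\int_BF_j(b+u)\,db
=\sum_{\lambda\in\Lambda}\kappa(\lambda)\int_Bf(b+\lambda)\,db .
\]
Here $\kappa(\lambda)$ is the number of pairs $(j,u)$ with $j\ge3$, $u\in U_j$,
$|u-\gamma_j|\le2r$ and $\lambda-u\in\Lambda_j$.

Let $u_0$ be the part of $\lambda$ made up of $\gamma_1$ and $\gamma_2$. By the
uniqueness of expansions, either $u=u_0$, or $u$ is the sum of $u_0$ and the
smallest generator occurring in $\lambda-u_0$. Each of these two values of $u$
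allows at most $M=\sup_t\#(\Gamma\cap[t,t+4r])$ values of $j$. So the last sum
is at most $2M\int_Bs<\infty$, which proves Step 2.

\medskip
\textbf{Step 3.} {\it We have $s(x)<\infty$ almost everywhere.}

Note that $B+U_j\subset C$. By Steps 1 and 2 and by \eqref{sort}, for almost
every $x$ there is $J(x)$ such that
\begin{equation}\label{good1}
x+\gamma_j\in C\ \text{ and }\ F_j(x)<\infty\quad\text{for all }j\ge J(x).
\end{equation}
By \eqref{erg}, for almost every $x$ there are also $k_j\in\N_0$ such that
\begin{equation}\label{good2}
x+k_j\gamma_j\in C\quad\text{for all }j\ge1.
\end{equation}
As $G$ is countable, for almost every $x$ all points of $x+G$ have these two
properties. Fix such an $x$ and put $J=J(x)$. Then
\[
s(x)=\sum_mF_J(x+m),\qquad m=a_1\gamma_1+\dots+a_{J-1}\gamma_{J-1},\quad
a_j\in\N_0.
\]
The terms in which $a_j\ge k_j$ for some $j<J$ add up to at most
$\sum_{j<J}s(x+k_j\gamma_j)$, and this is finite by \eqref{good2}. Finitely many
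$m$ remain. For each of them let $J'=\max\{J,J(x+m)\}$. By \eqref{sort} and
\eqref{good1},
\[
F_J(x+m)=F_{J'}(x+m)+\sum_{J\le j<J'}F_j(x+m+\gamma_j)
\le F_{J'}(x+m)+\sum_{J\le j<J'}s(x+\gamma_j)<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (i) is necessary because $s$ is measurable and
$s(x+\lambda)\le s(x)$. Condition (ii) is necessary by Lemma \ref{thin}.

Suppose that $C$ satisfies both. First we find a characteristic function $f$
with $C(f,\Lambda)=C$ up to a null set. If $\Gamma$ is thin, take $f=0$ or
$f=1$. If $\Gamma$ is thick, choose increasing sequences of compact sets
$A_k\subset\R\setminus C$ and $B_k\subset C$ whose unions have full measure in
$\R\setminus C$ and in $C$. Lemma \ref{thick} gives compact sets
$E_k\subset(k,\infty)$ with
\[
A_k\subset E_k-\Lambda,\qquad\mu\big(B_k\cap(E_k-\Lambda)\big)<2^{-k}.
\]
Let $f$ be the characteristic function of $\bigcup_kE_k$. For
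$x\in\bigcup_kA_k$ the set $x+\Lambda$ meets $E_k$ for all large $k$, so
$s(x)=\infty$. For almost every $x\in\bigcup_kB_k$ it meets only finitely many
of the bounded sets $E_k$, so $s(x)<\infty$.

It remains to remove the exceptional set. It is contained in a null set $Z$
with $Z+G=Z$. Changing $f$ on $Z$ affects neither its measurability nor the
values of $s$ outside $Z$. We redefine $f$ separately on each coset
$X\subset Z$ of $G$.

If $X\subset C$, put $f=0$ on $X$. Otherwise let $(a_k)$ be a sequence in
$X\setminus C$ that takes each value of this set infinitely often, and let
$(b_l)$ list the points of $X\cap C$, if there are any. Choose
$\beta_k\in\Gamma$ so large that $a_k+\beta_k>k$ and $\beta_k$ does not occur
in $a_k-b_l$ for any $l\le k$. On $X$ let $f$ be the characteristic function of
$\{a_k+\beta_k:k\in\N\}$. Then $s=\infty$ on $X\setminus C$.

If $b_l+\lambda=a_k+\beta_k$ with $\lambda\in\Lambda$ and $k\ge l$, then
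$\beta_k$ occurs in $\lambda$. This gives $a_k=b_l+(\lambda-\beta_k)\in C$, a
contradiction. Hence $s(b_l)<l$ for every $l$, and $C(f,\Lambda)=C$.
\end{proof}

\section{The growth of $\sum f(nx)$ for periodic $f$}\label{sec3}

Let $\T=\R/\Z$. For real $t\ge1$ put
\[
M_tf(x)=\frac1{\lfloor t\rfloor}\sum_{n\le t}f(nx).
\]

\begin{theorem}\label{khin}
For every $f\in L^1(\T)$ and $\alpha>0$,
\begin{equation}\label{weak}
\mu\Big\{x:\ \sup_{N\ge3}\frac{M_N|f|(x)}{\log N}>\alpha\Big\}
\le\frac{171}{\alpha}\,\|f\|_1 ,
\end{equation}
and
\[
\sum_{n\le N}f(nx)=o(N\log N)\quad\text{for almost every }x.
\]
On the other hand, if $w(N)>0$ and $w(N)=o(\log N)$, then there is a
non-negative $f\in L^1(\T)$ with $\limsup_NM_Nf/w(N)=\infty$ almost everywhere.
\end{theorem}

\begin{remark}
The upper bound is the new part. Its proof works for any action of the
multiplicative semigroup $\N$ by measure preserving maps. The example showing
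that it is sharp follows the ideas of \cite{M,QW} and is included for
completeness.
\end{remark}

We first show that the distribution of $M_tf$ becomes less spread out as $t$
grows, provided that $t$ is chosen at random in a suitable way. For $\sigma>1$
let $t_\sigma$ be a random variable on $[1,\infty)$ with density
\begin{equation}\label{dens}
\frac{\sigma\lfloor t\rfloor}{\zeta(\sigma)\,t^{\sigma+1}}\ \ge\
\frac{\sigma-1}{2\,t^{\sigma}} .
\end{equation}
The inequality holds because $\zeta(\sigma)\le\sigma/(\sigma-1)$. The next
proof uses the known coupling of the zeta distributions by independent
multiplicative increments, see Lloyd \cite{L}. This coupling has also been
applied to primitive sets in \cite{A}.

\begin{lemma}\label{mono}
If $0\le f\in L^1(\T)$, $a\ge0$ and $1<\sigma'<\sigma$, then
\[
\E\int_\T(M_{t_{\sigma'}}f-a)_+\ \le\ \E\int_\T(M_{t_\sigma}f-a)_+ .
\]
\end{lemma}

\begin{proof}
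Let $n\in\N$ and $y\ge1$ be independent random variables, where $n$ takes the
value $m$ with probability $m^{-\sigma}/\zeta(\sigma)$ and $y$ has density
$\sigma y^{-\sigma-1}$. Put $t=ny$. The pair $(n,t)$ has density
$\sigma t^{-\sigma-1}/\zeta(\sigma)$ on $\{n\le t\}$. Thus $t$ has the law of
$t_\sigma$, and given $t$ the variable $n$ is uniform on
$\{1,\dots,\lfloor t\rfloor\}$.

There are random variables $d\in\N$ and $z\ge1$, independent of each other and
of $(n,y)$, such that $n'=nd$ and $y'=yz$ have the corresponding laws with
$\sigma'$ in place of $\sigma$. Indeed, the Dirichlet series
\[
\frac{\zeta(\sigma'+\theta)}{\zeta(\sigma+\theta)}
=\prod_p\frac{1-p^{-\sigma-\theta}}{1-p^{-\sigma'-\theta}}
\]
in $\theta$ has non-negative coefficients. After normalization at $\theta=0$ it
is therefore equal to $\E\,d^{-\theta}$ for a suitable $d$. Let $z=1$ with
probability $\sigma'/\sigma$, and otherwise let $z$ have density
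$\sigma'z^{-\sigma'-1}$. Then for $\theta\ge0$
\[
\E\,(yz)^{-\theta}=\frac{\sigma}{\sigma+\theta}
\Big(\frac{\sigma'}{\sigma}+\frac{\sigma-\sigma'}{\sigma}\cdot
\frac{\sigma'}{\sigma'+\theta}\Big)=\frac{\sigma'}{\sigma'+\theta},
\]
as required.

Now $t'=n'y'=tdz$ has the law of $t_{\sigma'}$, and it is a function of
$(t,d,z)$. So for each fixed $x$
\[
M_{t'}f(x)=\E\big[f(n'x)\mid t'\big]
=\E\Big[\E\big[f(ndx)\mid t,d,z\big]\Bigm| t'\Big]
=\E\big[M_tf(dx)\mid t'\big].
\]
Jensen's inequality gives $\E(M_{t'}f(x)-a)_+\le\E(M_tf(dx)-a)_+$. Integrate
over $\T$ and use that multiplication by $d$ preserves $\mu$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{khin}]
We may assume that $f\ge0$. Fix $\beta>0$. For $k\ge0$ put
\[
\sigma_k=1+2^{-k},\qquad a_k=2^k\beta,\qquad
\Phi_k(a)=\E\int_\T(M_{t_{\sigma_k}}f-a)_+ .
\]
By Lemma \ref{mono} we have $\Phi_{k+1}\le\Phi_k$, and hence
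\begin{equation}\label{tel}
\sum_{k\ge0}\big(\Phi_k(a_k)-\Phi_k(a_{k+1})\big)
\le\sum_{k\ge0}\big(\Phi_k(a_k)-\Phi_{k+1}(a_{k+1})\big)
\le\Phi_0(a_0)\le\|f\|_1 .
\end{equation}
If $2^k\le\log t\le2^{k+1}$, then $a_{k+1}\le2\beta\log t$, and by \eqref{dens}
the density of $t_{\sigma_k}$ at $t$ is at least $2^{-k}/(2e^2t)$. Consequently
\begin{align*}
\Phi_k(a_k)-\Phi_k(a_{k+1})&\ge a_k\,\E\,\mu\{M_{t_{\sigma_k}}f>a_{k+1}\}\\
&\ge\frac{\beta}{2e^2}\int_{2^k\le\log t\le2^{k+1}}
\mu\{M_tf>2\beta\log t\}\,\frac{dt}t .
\end{align*}
Let $V(x)$ be the measure, with respect to $dt/t$, of the set of $t\ge e$ for
which $M_tf(x)>2\beta\log t$. Summing over $k$ and using \eqref{tel} we obtain
\begin{equation}\label{V}
\int_\T V\le\frac{2e^2}{\beta}\,\|f\|_1 .
\end{equation}

Suppose that $N\ge3$ and $M_Nf(x)>8\beta\log N$. Then for every $t\in[N,2N]$
\[
M_tf(x)\ge\tfrac12M_Nf(x)>4\beta\log N\ge2\beta\log t .
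\]
So $V(x)\ge\log2$, and $V(x)=\infty$ if there are infinitely many such $N$.
Taking $\beta=\alpha/8$ in \eqref{V} gives \eqref{weak}, since
$16e^2/\log2<171$. Moreover, $V$ is finite almost everywhere, so
$\limsup_NM_Nf/\log N\le8\beta$ almost everywhere. Finally let $\beta\to0$.
\end{proof}

The following standard device is used for the example and again in Section
\ref{sec4}. For $E\subset\T$ and $\mathcal M\subset\N$ write
$E^{\mathcal M}=\{x:\ mx\in E\text{ for some }m\in\mathcal M\}$.

\begin{lemma}\label{amp}
Let $E,H\subset\T$ be measurable with $\mu(H)>0$, and let $h,q\in\N$. There is
a finite set $\mathcal M$ of integers coprime to $q$ such that
\[
\mu(E^{\mathcal M})\le2h\,\frac{\mu(E)}{\mu(H)}\qquad\text{and}\qquad
\mu(H^{\mathcal M})\ge1-2e^{-h}.
\]
\end{lemma}

\begin{proof}
By Fej\'er's lemma, $\mu\{x\in U:mx\in U'\}\to\mu(U)\mu(U')$ as $m\to\infty$
for all measurable $U,U'$. Choose $L=\lceil h/\mu(H)\rceil\le2h/\mu(H)$
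integers coprime to $q$, each sufficiently large in terms of the earlier ones.
Then the complement of $H^{\mathcal M}$ has measure at most
$(1-\mu(H))^L+e^{-h}\le2e^{-h}$, while $\mu(E^{\mathcal M})\le L\mu(E)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{khin}]
Fix $h\in\N$, and choose $K\ge h+1$ such that $w(2^j)\le j/(4h^4)$ for all
$j>K$. Let $Q$ be the least common multiple of $1,\dots,4^K$. Let $\mathcal R$
be the set of divisors of a power of $Q$, taken so high that at least half of
the elements of $\mathcal R$ are multiples of $Q$.

Choose a short interval $I$ around an irrational point such that the sets $rI$,
$r\in\mathcal R$, are disjoint in $\T$. The sets $Y_r=\{x:rx\in I\}$ have equal
measures. They are disjoint, because $x\in Y_r\cap Y_{r'}$ would give
$rr'x\in rI\cap r'I$.

There is a residue $a$ modulo $K$ such that at most $2\#\mathcal R/K$ elements
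$r\in\mathcal R$ satisfy $\lfloor\log_2r\rfloor\equiv a$ or $a+1$. Let $E$ be
the union of the corresponding sets $Y_r$, and let $H$ be the union of the
$Y_r$ with $Q\mid r$. Then $\mu(E)\le4\mu(H)/K$.

If $x\in Y_r$ and $Q\mid r$, choose $j\in(K,2K]$ with
$\lfloor\log_2r\rfloor-j\equiv a$ modulo $K$. For $2^{j-1}<n\le2^j$ we have
$nx\in Y_{r/n}\subset E$, so $M_{2^j}\chi_E(x)\ge1/2$.

Take $\mathcal M$ from Lemma \ref{amp} and put
$f_h=h^{-3}K\chi_{E^{\mathcal M}}$. Then $\|f_h\|_1\le8h^{-2}$. Since the
averages commute with the maps $x\mapsto mx$, at every point of
$H^{\mathcal M}$ there is $j\in(K,2K]$ with
$M_{2^j}f_h\ge K/(2h^3)\ge h\,w(2^j)$. By the Borel--Cantelli lemma,
$f=\sum_hf_h$ has the required property.
\end{proof}

\section{The converse of Jessen's theorem}\label{sec4}

\begin{theorem}\label{conv}
For an infinite set $\mathcal N\subset\N$ the following are equivalent.
\begin{itemize}
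\item[(a)] For every $f\in L^1(\T)$ we have $R_nf\to\int f$ almost everywhere
as $n\to\infty$ in $\mathcal N$.
\item[(b)] $\mathcal N$ is a union of finitely many chains.
\end{itemize}
Moreover, suppose that (b) fails, and let $\phi:[0,\infty)\to[0,\infty)$ be
non-decreasing with $\phi(0)=0$ and $\phi(t)=o(t\log t/\log\log t)$. Then there
is $f\ge0$ such that $f$ and $\phi(f)$ are integrable and
$\limsup_{n\in\mathcal N}R_nf=\infty$ almost everywhere.
\end{theorem}

\begin{remark}
The condition on $\phi$ cannot be weakened. Let $p_j$ be the $j$th prime. The
numbers $p_1\cdots p_k/p_j$, $j\le k$, do not satisfy (b), and Karagulyan
\cite{K} proved that along them the Riemann sums converge for all $f$ in
$L\log L/\log\log L$. He also showed that this class is optimal for that
particular set.

For differentiation bases of planar dyadic rectangles, a dichotomy of the same
kind is due to Stokolos \cite{S}. The product model used below goes back to
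\cite{DP,K}.
\end{remark}

The combinatorial lemma that we need belongs to the family of results on
unavoidable traces of set systems, see Balogh and Bollob\'as \cite{BB}.

\begin{lemma}\label{ramsey}
For every $k\ge2$ there is $K$ with the following property. Among any $K$ sets,
none of which contains another, there are $k$ sets $I_1,\dots,I_k$ and a finite
set $J$ such that the traces $I_l\cap J$ are distinct and all have the same
cardinality $r$, where $1\le r<k$. Each point of $J$ belongs to some, but not
all, of the $K$ sets.
\end{lemma}

\begin{proof}
Number the sets. For $a<b$ choose $u(a,b)\in I_a\setminus I_b$ and
$v(a,b)\in I_b\setminus I_a$. Colour each triple $a<b<c$ by the truth values of
\[
u(b,c)\in I_a,\qquad u(a,c)\in I_b,\qquad u(a,b)\in I_c,
\]
and of the same three statements for $v$. If $K$ is large, Ramsey's theorem
gives $k+2$ indices all of whose triples have the same colour. Rename them
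$0,1,\dots,k+1$. Below, $j$ and $l$ run through $1,\dots,k$.

If the middle statement for $u$ is false, put $u_j=u(j,k+1)$. Then the set
$\{l:u_j\in I_l\}$ equals $\{j\}$ for all $j$, or it equals $\{l:l\le j\}$ for
all $j$. If the middle statement is true, put $u_j=u(0,j)$. Then this set
equals $\{l:l\ne j\}$ for all $j$, or it equals $\{l:l<j\}$ for all $j$.

In the cases $\{j\}$ and $\{l:l\ne j\}$ we take $J=\{u_1,\dots,u_k\}$. In the
other two cases we have points $u'_1,\dots,u'_{k-1}$ such that $u'_j\in I_l$ if
and only if $l\le j$.

Apply the same argument to $v$, with the order of the indices reversed. It
gives either a suitable $J$, or points $v'_1,\dots,v'_{k-1}$ such that
$v'_j\in I_l$ if and only if $l>j$. In the remaining case let $J$ consist of
all the $u'_j$ and $v'_j$. Each $I_l$ then contains exactly one point of every
pair $\{u'_j,v'_j\}$, and the traces are distinct.
\end{proof}

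\begin{lemma}\label{test}
Suppose that $\mathcal N$ is not a finite union of chains, and let $k\ge2$.
Then there are $n_1,\dots,n_k\in\mathcal N$ larger than $k$, sets
$E,H\subset\T$ of positive measure, and a number $\tau$ with
$(2k)^{-k}\le\tau\le(2k)^{-1}$, such that
\[
\max_{l\le k}R_{n_l}\chi_E\ge\tau\ \text{ on }H\qquad\text{and}\qquad
\mu(H)\ge\frac{k}{2e}\cdot\frac{\mu(E)}{\tau}.
\]
\end{lemma}

\begin{proof}
Dilworth's theorem \cite{D} says that a partially ordered set with no antichain
of more than $m$ elements is a union of $m$ chains. Hence
$\mathcal N\cap(k,\infty)$ contains arbitrarily large finite antichains for
divisibility.

Put $Q=2k^2$, and let $v_p(n)$ be the exponent of the prime $p$ in $n$. Split a
very large antichain according to the residues of $v_p(n)$ modulo $Q$, for all
$p\le Q$. One of the classes contains an antichain $\mathcal A$ with $K$
elements, where $K$ is given by Lemma \ref{ramsey}. For $m,n\in\mathcal A$ and
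every prime $p$,
\begin{equation}\label{gap}
v_p(m)>v_p(n)\quad\Longrightarrow\quad p^{v_p(m)-v_p(n)}\ge Q .
\end{equation}

Let $L$ be the least common multiple of $\mathcal A$. Write $x\in\T$ as
$y+a/L$, with $0\le y<1/L$ and $a\in\Z/L\Z=\prod_p\Z/p^{v_p(L)}\Z$, and expand
the $p$-component of $a$ in base $p$. For $n\in\mathcal A$ the operator $R_n$
averages over the subgroup of order $n$. In other words, it integrates out the
$v_p(n)$ most significant digits of each component.

For every $p$ cut the string of digits into blocks at the positions $v_p(n)$,
$n\in\mathcal A$, counted from the most significant digit. The blocks are
independent coordinates $x_i$, each uniformly distributed on a finite set
$\Omega_i$. The operator $R_n$ integrates out the coordinates in a certain
index set $I(n)$, and $I(m)\subset I(n)$ if and only if $m\mid n$. By
\eqref{gap}, if $i$ belongs to some but not all of the sets $I(n)$, then
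$\#\Omega_i\ge Q$.

Lemma \ref{ramsey} provides $n_1,\dots,n_k\in\mathcal A$, $J$ and $r$. Write
$I_l=I(n_l)$. For $i\in J$ choose $A_i\subset\Omega_i$ whose density $\theta_i$
satisfies
\[
\frac1{2k}\le\theta_i\le\frac1{2k}+\frac1Q=\frac1{2k}\Big(1+\frac1k\Big)
\le\frac1k .
\]
Put $\tau=(2k)^{-r}$ and
\[
E=\{x_i\in A_i\text{ for all }i\in J\},\qquad
H_l=\{x_i\in A_i\text{ for all }i\in J\setminus I_l\},\qquad H=\bigcup_lH_l .
\]
On $H_l$ the function $R_{n_l}\chi_E$ equals
$\tau_l=\prod_{i\in J\cap I_l}\theta_i$, and $\tau\le\tau_l\le e\tau$. Also
$\mu(H_l)=\mu(E)/\tau_l$.

If $l\ne l'$, there is $i\in(J\cap I_l)\setminus I_{l'}$, because the traces
are distinct and of equal size. Hence
$\mu(H_l\cap H_{l'})\le\theta_i\mu(H_l)\le\mu(H_l)/k$. It follows that
\[
\mu(H)\ge\sum_l\mu(H_l)-\frac12\sum_{l\ne l'}\mu(H_l\cap H_{l'})
\ge\frac12\sum_l\mu(H_l)\ge\frac k{2e}\cdot\frac{\mu(E)}\tau .\qedhere
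\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Theorem \ref{jessen} shows that (b) implies (a). It is therefore enough to prove
the last assertion. Fix $h\in\N$, and apply Lemma \ref{test} with a large
$k\ge h$. Then apply Lemma \ref{amp} with $q=n_1\cdots n_k$, and put
\[
t=h/\tau,\qquad f_h=t\,\chi_{E^{\mathcal M}} .
\]
If $m$ is coprime to $n$, then $R_n$ commutes with composition by
$x\mapsto mx$. Hence $\max_lR_{n_l}f_h\ge h$ on $H^{\mathcal M}$, a set of
measure at least $1-2e^{-h}$.

We have $\mu(E^{\mathcal M})\le4eh\tau/k\le11h^2/(kt)$, and so
\[
\int f_h\le\frac{11h^2}k,\qquad
\int\phi(f_h)\le\frac{11h^2}k\cdot\frac{\phi(t)}t .
\]
Since $2k\le t\le(2k)^{k+1}$, we have $\log t/\log\log t\le3k$ for large $k$.
Thus both integrals tend to $0$ as $k\to\infty$ with $h$ fixed. Choose $k$,
depending on $h$, so that both are at most $2^{-h}$.

Let $f=\sup_hf_h$. The supports of the $f_h$ have summable measures, so at
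almost every point only finitely many $f_h$ are non-zero. Therefore
$\int f\le1$ and $\int\phi(f)\le1$. By the Borel--Cantelli lemma, for almost
every $x$ and all large $h$ there is $n\in\mathcal N$ with $n>h$ and
$R_nf(x)\ge h$.
\end{proof}

\end{document}
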